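\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\TT}{{\mathbb{T}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cY}{{\mathcal{Y}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\ab}{{\mathrm{ab}}}

\begin{document}

\title{Power Maps of $p$-Group Extensions and the Exponent of the Schur Multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every prime $p$ and every $k\geq 1$, we construct a finite
$p$-group of exponent $p^k$ whose Schur multiplier has an element of
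order $p^{\lfloor 3k/2\rfloor}$. Thus Schur's exponent conjecture
fails at every prime, and the ratio of the two exponents is
unbounded. The same growth occurs in the Bogomolov multiplier, which
disproves a conjecture of Moravec. The groups are iterated extensions
with kernels of exponent $p$. The main step uses the nonlinearity of
the $p$-power map to divide an unramified cohomology class by $p^2$
in a single such extension.
\end{abstract}

\section{Introduction}\label{sect:intro}

Let $G$ be a finite $p$-group and let $M(G)=H_2(G,\ZZ)$ be its Schur
multiplier. If $\TT=\RR/\ZZ$, then the dual of $M(G)$ is
$$H^2(G,\TT)\cong H^3(G,\ZZ).$$
A class in $H^2(G,\TT)$ is called \emph{unramified} if it restricts
to zero on every abelian subgroup. These classes form the Bogomolov
multiplier $B_0(G)$ (see \cite{Bog}). It is an old problem to bound
the exponent of $M(G)$ in terms of the exponent of $G$, and a
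conjecture attributed to Schur asserts that $\exp M(G)$ divides
$\exp G$. Bayes, Kautsky and Wamsley \cite{BKW} found a group of
exponent $4$ whose multiplier has exponent $8$. Much later,
Vaughan-Lee \cite{VL} found groups of exponents $5$ and $9$ whose
multipliers have exponents $25$ and $27$. In the other direction,
Moravec \cite{Mo1} proved that $\exp M(G)$ is bounded by some function
of $\exp G$, and he has recently extended this to homology in any
fixed degree \cite{Mo3}.

In all the examples known to us, the ratio $\exp M(G)/\exp G$ is at
most $p$, and it has been conjectured that this is always so (see
\cite{Th}). Moravec \cite{Mo2} conjectured that $\exp M(G)$ divides
$(\exp G)^2$ and that $\exp B_0(G)$ divides $\exp G$. He proved the
second statement for groups of class at most $5$, among others. Xing
and Zheng \cite{XZ} proved it for $p$ odd and class at most $2p-1$.

Higher torsion in the integral cohomology of $p$-groups was studied
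by Browder and Pakianathan \cite{BrPa}, and by Pakianathan and Yal\c
c\i n \cite{PaYa}, through the $p$-power map $W\to V$ of a central
extension of elementary abelian groups. This map is linear for $p$
odd but quadratic for $p=2$, which is the difficulty addressed in
\cite{PaYa}. At an odd prime the same nonlinearity appears in groups
of class $p$, where the power map has degree $p$. In this paper we
use it as a source of torsion in degree three. Our main result is the
following:

\begin{thm}\label{thm:schur}
For every prime $p$ and every $k\geq 1$, there is a finite $p$-group
$G$ of exponent $p^k$ such that $M(G)$ has an element of order
$p^{\lfloor 3k/2\rfloor}$.
\end{thm}

Hence Schur's conjecture fails for every exponent $p^k$ with $k\geq2$,
and for no prime is $\exp M(G)$ bounded by a constant multiple of
$\exp G$. We obtain the same growth for unramified classes, so the
conjecture on $B_0(G)$ is also false at every prime.

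\begin{thm}\label{thm:bog}
For every prime $p$ and every odd $k\geq 3$, there is a finite
$p$-group $G$ of exponent $p^k$ such that $B_0(G)$ has an element of
order $p^{(3k-1)/2}$.
\end{thm}

Both theorems are deduced in Section \ref{sect:proofs} by applying
the two parts of the next result alternately.

\begin{thm}\label{thm:steps}
Let $G$ be a finite $p$-group and let $\alpha\in H^2(G,\TT)$ have
order $m>1$.
\begin{enumerate}
\item[(i)] There is a finite $p$-group $H$, of exponent dividing
$p\cdot\exp G$, such that $B_0(H)$ has an element of order $pm$.
\item[(ii)] If $\alpha$ is unramified, there is a finite $p$-group
$H$, of exponent dividing $p\cdot \exp G$, such that $H^2(H,\TT)$ has
an element of order $p^2m$.
\end{enumerate}
\end{thm}

In both parts, $H$ is a quotient of a surface group, and it is an
extension of $G\times E$ by a group of exponent $p$, where $E$ is
elementary abelian. The fundamental class of the surface guarantees
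that $\alpha$ keeps its order under inflation. One factor of $p$ is
gained by taking a root of a character. The obstruction to gaining a
second factor is a $1$-cocycle $c$ with values in linear forms. We
show that $c^p$ is the coboundary of a form $\phi$ of degree $p$, and
we cancel the obstruction using a central extension whose $p$-power
map is $\phi$.

The fact that the n\mbox{}onadditive part of a power map produces torsion in
free central extensions goes back to Gupta \cite{Gup} and Kuz'min.
The use of symmetric powers of relation modules in \cite{KKS} is
close in spirit to Section \ref{sect:relation}. The argument in
Section \ref{sect:descent} is an explicit form of the vanishing of
products in negative Tate cohomology, studied by Benson and Carlson
\cite{BeCa}.

We do not settle the conjecture that $\exp M(G)$ divides
$(\exp G)^2$, and we do not know whether the power $3/2$ is best
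possible. Theorem \ref{thm:schur} shows that no smaller power can
occur in a general upper bound.

The sections are arranged as follows. In Section
\ref{sect:surface}, we describe cohomology classes by invariant
characters and introduce an operation called stabilization. Part (i)
of Theorem \ref{thm:steps} is proved in Section \ref{sect:unramified}.
In Section \ref{sect:powermap}, we reduce part (ii) to the existence
of the form $\phi$. We construct $\phi$ on the relation module in
Section \ref{sect:relation} and descend it to the homology of the
surface in Section \ref{sect:descent}. The proofs are completed in
Section \ref{sect:proofs}.

\section{Surface presentations of $p$-groups}\label{sect:surface}

We write $\FF$ for the field with $p$ elements and identify its
additive group with $p^{-1}\ZZ/\ZZ\subset\TT$. A \emph{character} is
a homomorphism to $\TT$. Groups act on functions by
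$(gf)(x)=f(g^{-1}x)$, and on normal subgroups by conjugation. For a
finite group $K$, we put $\tr_K=\sum_{g\in K}g$. In a free
$\FF K$-module, every invariant element is in the image of $\tr_K$
and every $1$-cocycle is a coboundary. Throughout, $G$ is a nontrivial
finite $p$-group.

\subsection{Invariant characters}

Let $G=F/R$ with $F$ free. An $F$-invariant character $\chi$ of $R$
defines a central extension
$$\widetilde G=(F\times \TT)/\{(x,-\chi(x))\mid x\in R\}$$
of $G$ by $\TT$, and hence a class $[\chi]\in H^2(G,\TT)$. The map
$\chi\mapsto[\chi]$ is additive and surjective, and restricting $\chi$
to a smaller normal subgroup of $F$ corresponds to inflation. Under
Hopf's formula $M(G)=(R\cap [F,F])/[R,F]$, the class $[\chi]$ is, up
to sign, the restriction of $\chi$. A central extension of an abelian
group by $\TT$ splits if and only if it is abelian. Therefore $[\chi]$
is unramified if and only if $\chi([x,y])=0$ for all $x,y\in F$ with
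$[x,y]\in R$.

\begin{defn}
A \emph{surface presentation} of $G$ is an epimorphism $F\to G$, where
$F$ is free on $a_1,b_1,\dots,a_d,b_d$, whose kernel $R$ contains
$$r=[a_1,b_1]\cdots[a_d,b_d].$$
We denote by $\pi$ the surface group $F/\langle\!\langle
r\rangle\!\rangle$, and by $N$ the image of $R$ in $\pi$.
\end{defn}

\begin{lem}\label{lem:presentation}
If $\alpha\in H^2(G,\TT)$ has order $m$, then there is a surface
presentation of $G$ and an invariant character $\chi$ of $R$ such
that $[\chi]=\alpha$ and $\chi(r)$ has order $m$.
\end{lem}

\begin{proof}
Write $G=F_0/R_0$ with $F_0$ free of finite rank, and let
$\alpha=[\chi_0]$. By Hopf's formula, there is an element
$\prod_i[x_i,y_i]\in R_0$ on which $\chi_0$ takes a value of order
$m$. After inserting factors $[x,1]$, we can assume that the $x_i$
generate $F_0$. Send $a_i$ to $x_i$ and $b_i$ to $y_i$, and pull back
$\chi_0$.
\end{proof}

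Let $\cG$ be the Cayley graph of a surface presentation. It has a
free $G$-action, and $H_1(\cG,\ZZ)=R_{\ab}$. Attaching a $2$-cell
along the loop $r$ at each vertex gives the closed oriented surface
with fundamental group $N$. Let $A\leq G$, and let $L\leq F$ and
$K\leq\pi$ be the preimages of $A$. The cellular chain complex of the
surface belonging to $K$ gives an exact sequence
\begin{equation}\label{eqn:surface}
0\to\ZZ\to\ZZ[A\backslash G]\to L_{\ab}\to K_{\ab}\to 0 .
\end{equation}
Here $1\in \ZZ$ maps to the sum of all cosets, the cosets map to the
classes of the $F$-conjugates of $r$, and $K_{\ab}$ is free abelian.

\begin{lem}\label{lem:roots}
Let $\xi$ be a character of $L$ which is constant on the
$F$-conjugates of $r$. Suppose that $q\geq1$ and $t\in\TT$ satisfy
$qt=\xi(r)$ and $|G:A|\,t=0$. Then there is a character $\psi$ of $L$
such that $q\psi=\xi$ and $\psi$ takes the value $t$ on every
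$F$-conjugate of $r$.
\end{lem}

\begin{proof}
By (\ref{eqn:surface}), the prescribed values define a character of
the subgroup of $L_{\ab}$ spanned by the conjugates of $r$. This
subgroup has a free complement, and on a basis of the complement we
choose $q$-th roots of the values of $\xi$.
\end{proof}

We will also use the $\FF G$-modules
$$X=H_1(\cG,\FF),\qquad W=H_1(N,\FF),\qquad P=\FF G .$$
The conjugates of $r$ define a map $P\to X$. If $B$ denotes its
image, then $W=X/B$, and the kernel of $P\to B$ is spanned by the sum
of all elements of $G$. So $B^*\subset P^*$ is the space of functions
on $G$ whose values have sum zero.

\subsection{Stabilization}

Let $E=E_1\times E_2$, where $E_1$ and $E_2$ are cyclic of order $p$.
The \emph{stabilization} of a surface presentation is the surface
presentation of $G^+=G\times E$ given by
$$F^+=F*\langle a,b,a',b'\rangle,\qquad r^+=r[a,b][a',b'],$$
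where $a$ and $a'$ map to generators of $E_1$ and $E_2$, and $b$ and
$b'$ map to $1$. Note that $\exp G^+=\exp G$.

The retraction $F^+\to F$ which kills the new generators takes $R^+$
into $R$ and $r^+$ to $r$. It induces maps $X^+\to X$, $B^+\to B$ and
$W^+\to W$, which are equivariant for the projection $G^+\to G$.
Whenever we stabilize, we pull back all characters and forms along
these maps. This does not change $\chi(r)$. It replaces $[\chi]$ by
its inflation, which has the same order and is unramified if $[\chi]$
is.

The projection $P^+\to P$ kills the sum of all elements of $G^+$, so
it induces a map $B^+\to P$ lifting $B^+\to B$. Thus elements of
$P^*$ pull back to $(B^+)^*$.

\begin{lem}\label{lem:stab}
\begin{enumerate}
\item[(i)] Let $f$ be the pullback to $(W^+)^*$ of an element of
$W^*$, or the pullback to $(B^+)^*$ of an element of $P^*$. Then, in
the same module, $f=\tr_{E_1}\mu=\tr_{E_2}\mu'$, where $\mu$ is fixed
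by $E_2$ and $\mu'$ is fixed by $E_1$.
\item[(ii)] The cup product of any two classes in
$H^1(N^+,\FF)=(W^+)^*$ which are pulled back from $W^*$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), it is enough by symmetry to find $\mu$. Let $\lambda\in P^*$.
Define $\mu(g,e)=\lambda(g)$ if $e\in E_2$, and $\mu(g,e)=0$
otherwise. The values of $\mu$ have sum $p\sum_g\lambda(g)=0$, so
$\mu\in(B^+)^*$, and it has the required properties.

Now let $\ell\in W^*$. Regard $\ell$ as a linear form on $X$
vanishing on $B$, and extend it to a function $\tilde\ell$ on the
edges of $\cG$. The edges of $\cG^+$ labelled by old generators are
the pairs $(y,e)$, where $y$ is an edge of $\cG$ and $e\in E$. Let
$\ell'$ take the value $\tilde\ell(y)$ on $(y,1)$ and the value zero
on all other edges of $\cG^+$. A loop reading $r^+$ consists of a
loop reading $r$, along which $e$ is constant, followed by new edges.
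Hence $\ell'$ vanishes on $B^+$ and defines an element of $(W^+)^*$.
The pullback of $\ell$ is $\tr_E\ell'$, so we can take
$\mu=\tr_{E_2}\ell'$.

For (ii), the map of surface groups $\pi^+\to\pi$ has degree one.
Therefore $N^+\to N$ has degree $|G^+|/|G|=p^2$, and it induces zero
on $H^2(-,\FF)$.
\end{proof}

\section{Construction of unramified classes}\label{sect:unramified}

In this section we prove part (i) of Theorem \ref{thm:steps}.

\begin{proof}[Proof of Theorem \ref{thm:steps}(i)]
Choose a surface presentation and a character $\chi$ as in Lemma
\ref{lem:presentation}. After several stabilizations, we can assume
that $G$ has a central elementary abelian subgroup $Z$ of order
divisible by $p^2m$. In particular, $Z$ has rank at least $3$. Choose
$t\in\TT$ with $pt=\chi(r)$, so that $t$ has order $pm$. By Lemma
\ref{lem:roots}, there is a character $\psi$ of $R$ with $p\psi=\chi$
which takes the value $t$ on all conjugates of $r$. Put
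$$R_0=R^p[R,R]\,\langle\!\langle r\rangle\!\rangle,\qquad
H=F/R_0=\pi/N^p[N,N].$$
Then $H$ is a finite $p$-group of exponent dividing $p\cdot\exp G$.

A character of $R$ which is killed by $p$ and vanishes on the
conjugates of $r$ must vanish on $R_0$. This applies to $g\psi-\psi$
for every $g\in F$. So the restriction of $\psi$ to $R_0$ is
invariant and defines a class $\alpha'\in H^2(H,\TT)$. Since
$p\alpha'$ is the inflation of $[\chi]$ and $\psi(r)=t$, the order of
$\alpha'$ is $pm$.

It remains to show that $\psi([x,y])=0$ whenever $x,y\in F$ and
$[x,y]\in R_0$. The images of $x$ and $y$ generate an abelian
subgroup $A\leq G$. Let $L\leq F$ and $K\leq\pi$ be its preimages.

We claim that $A$ is cyclic. Otherwise there is an epimorphism
$(\lambda_1,\lambda_2):A\to\FF^2$. Since $A$ has rank two, there is a
subgroup $Z_1\leq Z$ of order $p$ with $A\cap Z_1=1$, and the
$\lambda_i$ extend to $A\times Z_1$. So the class
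$\lambda_1\cup\lambda_2\in H^2(K,\FF)$ is restricted from a surface
group containing $K$ with index $p$, and hence it is zero. This means
that $K\to\FF^2$ lifts to the Heisenberg group of order $p^3$. The
lift takes $N$ into the center, so it kills $N^p[N,N]$, and in
particular the image of $[x,y]$. But $x$ and $y$ map to a basis of
$\FF^2$, and lifts of a basis to the Heisenberg group do not commute.
This proves the claim.

Since $L/R=A$ is cyclic and $\chi$ is invariant, $\chi$ extends to a
character $\xi$ of $L$. Also $|A\cap Z|\leq p$, so $pm$ divides
$|G:A|$. By Lemma \ref{lem:roots}, there is a character $\psi_L$ of
$L$ with $p\psi_L=\xi$ which takes the value $t$ on all conjugates of
$r$. The character $\psi_L|_R-\psi$ is killed by $p$ and vanishes on
the conjugates of $r$, so it vanishes on $R_0$. Therefore
$\psi([x,y])=\psi_L([x,y])=0$.
\end{proof}

\section{The $p$-power map of a surface group}\label{sect:powermap}

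Let $\alpha\in H^2(G,\TT)$ have order $m>1$, and choose a surface
presentation and a character $\chi$ as in Lemma
\ref{lem:presentation}. After stabilizing, we can assume that $p^2m$
divides $|G|$. By Lemma \ref{lem:roots}, there is a character $\psi$
of $R$ such that $p^2\psi=\chi$ and $\psi$ takes a constant value, of
order $p^2m$, on the conjugates of $r$. For $g\in G$, put
\begin{equation}\label{eqn:cocycle}
c_g=p\,(g\psi-\psi).
\end{equation}
This character is killed by $p$ and vanishes on the conjugates of
$r$. Thus $c$ is a $1$-cocycle on $G$ with values in
$W^*\subset X^*$. We keep this notation in Sections
\ref{sect:relation} and \ref{sect:descent}. The stated properties of
$\psi$ and $c$ are preserved by stabilization.

We write $S^i$ for the $i$-th symmetric power, so that $S^p(W^*)$ is
the space of forms of degree $p$ on $W$. The next lemma shows that
suitable forms of this degree occur as $p$-power maps. Let
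$\gamma_i(N)$ denote the lower central series of $N$, and let
$$N_0=N^p\,\gamma_{p+1}(N).$$

\begin{lem}\label{lem:powermap}
Suppose that $\phi\in S^p(W^*)$ is a polynomial in linear forms whose
pairwise cup products in $H^2(N,\FF)$ vanish. Then there is a
homomorphism $\theta:N_0\to\FF$ which vanishes on $\gamma_{p+1}(N)$
and satisfies $\theta(n^p)=\phi(\bar n)$ for all $n\in N$. Here
$\bar n$ is the image of $n$ in $W$.
\end{lem}

\begin{proof}
Let $J$ be the augmentation ideal of $\FF N$. The graded algebra
$\bigoplus_i J^i/J^{i+1}$ is the tensor algebra on $W=J/J^2$ modulo
the ideal generated by
$$\omega=\sum_j (u_j\otimes v_j-v_j\otimes u_j),$$
where $u_j,v_j$ is the basis of $W$ given by standard generators of
the surface group $N$ (see \cite{Lab}). For $\ell,\ell'\in W^*$, the
value $(\ell\otimes\ell')(\omega)$ is, up to sign, the cup product of
$\ell$ and $\ell'$ evaluated on the fundamental class.

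Write $\phi$ as a sum of products $\ell_1\cdots\ell_p$ of the given
linear forms. The corresponding sum of tensors
$\ell_1\otimes\cdots\otimes\ell_p$ vanishes on the degree $p$ part of
the ideal $(\omega)$. It therefore defines a linear form $\Theta$ on
$J^p/J^{p+1}$ with $\Theta((n-1)^p)=\phi(\bar n)$. We have
$n^p-1=(n-1)^p$ in $\FF N$, and $\gamma_{p+1}(N)\subset 1+J^{p+1}$.
So $N_0\subset 1+J^p$, and $\theta(x)=\Theta(x-1)$ is the required
homomorphism.
\end{proof}

\begin{pro}\label{pro:reduction}
Suppose that there is a form $\phi\in S^p(W^*)$ such that
\begin{equation}\label{eqn:coboundary}
g\phi-\phi=c_g^{\,p}\qquad\text{for all } g\in G .
\end{equation}
Then there is a finite $p$-group $H$, of exponent dividing
$p\cdot\exp G$, such that $H^2(H,\TT)$ has an element of order
$p^2m$.
\end{pro}

\begin{proof}
Stabilize once more. Equation (\ref{eqn:coboundary}) still holds, and
by Lemma \ref{lem:stab}(ii), $\phi$ now satisfies the hypothesis of
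Lemma \ref{lem:powermap}. Let $\theta$ be the resulting homomorphism,
and put $H=\pi/N_0$. The group $N/N_0$ is finitely generated,
nilpotent and of exponent $p$. So $H$ is a finite $p$-group of
exponent dividing $p\cdot\exp G$.

Let $R_0\leq R$ be the preimage of $N_0$ in $F$. It is generated by
the conjugates of $r$, by $\gamma_{p+1}(R)$, and by the elements
$x^p$ with $x\in R$. Regard $\theta$ as a character of $R_0$, and
define
$$\chi'=\psi|_{R_0}-\theta .$$
Let $g\in F$. Both $g\psi-\psi$ and $g\theta-\theta$ vanish on the
conjugates of $r$ and on $\gamma_{p+1}(R)$. For $x\in R$, we have
$$(g\theta-\theta)(x^p)=(g\phi-\phi)(\bar x)=c_g(\bar x)^p
=c_g(\bar x)=(g\psi-\psi)(x^p).$$
Hence $\chi'$ is $F$-invariant. Now $p^2\chi'=\chi|_{R_0}$, and
$\chi'(r)=\psi(r)$ has order $p^2m$. So $[\chi']\in H^2(H,\TT)$ has
order $p^2m$.
\end{proof}

\section{Forms on the relation module}\label{sect:relation}

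In this section we solve equation (\ref{eqn:coboundary}) in the larger
space $S^p(X^*)$. This is the only place where we need $\alpha$ to be
unramified.

\begin{pro}\label{pro:relation}
Suppose that $\alpha$ is unramified. Then there is a form
$\phi\in S^p(X^*)$ satisfying \textup{(\ref{eqn:coboundary})} whose
pullback along $P\to X$ lies in $\tr_G S^p(P^*)$.
\end{pro}

We first fix some notation. For a finite dimensional $\FF$-vector
space $U$, let $\Gamma^pU\subset U^{\otimes p}$ be the space of
symmetric tensors. It is dual to $S^p(U^*)$. Let
$$\nu:\Gamma^pU\to U$$
be the natural linear map dual to $\ell\mapsto\ell^p$. A basis of $U$
gives a basis of $\Gamma^pU$, indexed by the multisets of $p$ basis
vectors and dual to the monomial basis of $S^p(U^*)$. The map $\nu$
sends $u^{\otimes p}$ to $u$ for each basis vector $u$, and it kills
the other basis elements.

If $G$ permutes the basis of $U$ freely, then it permutes the basis
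of $\Gamma^pU$. The stabilizer of a multiset acts freely on its
underlying set and preserves multiplicities. So the stabilizer is
trivial unless the multiset is an orbit of a subgroup $C$ of order
$p$, in which case it is $C$. We call the basis elements of the
second kind \emph{singular}. They are killed by $\nu$.

\subsection{An enlargement of the Cayley graph}

We define a $G$-graph $\cY$ containing $\cG$. For each subgroup
$C\leq G$ of order $p$ and each coset $S=Cg$, add a vertex $o_S$,
together with an edge $[o_S,s]$ from $o_S$ to each $s\in S$. The
stabilizer of $o_S$ is $C$. For each ordered pair of distinct cosets
$S,S'$ of the same subgroup $C$, add an oriented edge from $o_S$ to
$o_{S'}$. These last edges are the only edges with nontrivial
stabilizer, and we call them \emph{fixed edges}. For every $C$ of
order $p$, the fixed subgraph $\cY^C$ is nonempty and connected. Put
$\cX=H_1(\cY,\FF)$.

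\begin{lem}\label{lem:extend}
If $\alpha$ is unramified, then $\chi$ extends from
$R_{\ab}=H_1(\cG,\ZZ)$ to a $G$-invariant character of
$H_1(\cY,\ZZ)$.
\end{lem}

\begin{proof}
Let $\widetilde G$ be the central extension defined by $\chi$. If $C$
has order $p$, then its preimage $\widetilde C$ is abelian, so the
identity map of $\TT$ extends to a character $\eta_C$ of
$\widetilde C$. The normalizer of $C$ centralizes $C$, because $G$ is
a $p$-group. Since $\alpha$ is unramified, it also centralizes
$\widetilde C$. So the characters $\eta_C$ can be chosen compatibly
with conjugation in $G$.

We construct a $\widetilde G$-equivariant flat $\TT$-bundle over
$\cY$. This means a $\TT$-torsor at each vertex and an isomorphism of
torsors along each edge, with a compatible action of $\widetilde G$
in which $\TT$ acts by translation. Over a vertex $g$ of $\cG$, take
the preimage of $g$ in $\widetilde G$. Along an edge of $\cG$, use
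right multiplication by the corresponding generator of $F$. Over the
orbit of a vertex $o_S$ with stabilizer $C$, take
$\widetilde G\times_{\widetilde C}\TT$, where $\widetilde C$ acts on
$\TT$ through $\eta_C$. Finally, on one edge in each new orbit of
edges, choose any isomorphism between the fibers at its ends, and
translate it by $\widetilde G$. This is consistent for the edges
$[o_S,s]$, whose stabilizer in $\widetilde G$ is $\TT$. It is also
consistent for a fixed edge, because its stabilizer $\widetilde C$
acts through $\eta_C$ at both ends.

The holonomy of this bundle is a $G$-invariant character of
$H_1(\cY,\ZZ)$, and on $H_1(\cG,\ZZ)$ it equals $\chi$.
\end{proof}

The group $H_1(\cG,\ZZ)$ is a direct summand of $H_1(\cY,\ZZ)$ with
free complement. So $p\psi$ extends to a character $\psi_1$ of
$H_1(\cY,\ZZ)$ such that $p\psi_1$ is the extension of $\chi$ given
by Lemma \ref{lem:extend}. The formula $c_g=g\psi_1-\psi_1$ then
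extends the cocycle (\ref{eqn:cocycle}) to a cocycle with values in
$\cX^*$.

\begin{lem}\label{lem:cyclic}
Let $C\leq G$ have order $p$.
\begin{enumerate}
\item[(i)] There is $\ell\in\cX^*$ such that $c_g=g\ell-\ell$ for all
$g\in C$.
\item[(ii)] A $C$-invariant cycle in $\cX$ which involves no fixed
edge lies in $\tr_C\cX$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $C$ acts freely on the cells outside $\cY^C$. Hence
$H_1(\cY,\cY^C;\ZZ)$ is the kernel of a surjection between free
$\ZZ C$-modules, and so it is projective. Since $\cY^C$ is connected,
it follows that $H_1(\cY,\ZZ)$ is the direct sum of the trivial
module $H_1(\cY^C,\ZZ)$ and a projective module.

In particular, the $C$-coinvariants of $H_1(\cY,\ZZ)$ are free
abelian. So there is a $C$-invariant character $\psi_C$ with
$p\psi_C=p\psi_1$, and $\ell=\psi_1-\psi_C$ proves (i).

Reducing the decomposition modulo $p$, we can write any
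$C$-invariant cycle as $y_0+\tr_Cy$, with $y_0\in H_1(\cY^C,\FF)$ and
$y\in\cX$. The edges of $\cY^C$ have coefficient zero in $\tr_Cy$.
Under the hypothesis of (ii), this forces $y_0=0$.
\end{proof}

\subsection{Construction of the form}

\begin{lem}\label{lem:factor}
The composite $\Gamma^pX\xrightarrow{\ \nu\ }X\subset\cX$ factors
through a free $\FF G$-module of finite rank.
\end{lem}

\begin{proof}
Let $\partial:C_1\to C_0$ be the cellular chain complex of $\cG$ with
coefficients in $\FF$, and let $\epsilon:C_0\to\FF$ be the
augmentation. Both modules have bases which are permuted freely by
$G$. Let $\kappa:\Gamma^pC_0\to C_0$ be the map which applies
$\epsilon$ to all tensor factors except the first. Then
$$\epsilon\kappa=\epsilon^{\otimes p}=\epsilon\nu,\qquad
\kappa\circ\Gamma^p(\partial)=0 .$$

We define a $G$-map $h:\Gamma^pC_0\to C_1(\cY,\FF)$ with
$\partial h=\nu-\kappa$. For one basis element $w$ in each free
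orbit, $(\nu-\kappa)(w)$ has augmentation zero, and we choose for
$h(w)$ any chain in $\cG$ with this boundary. A singular basis
element $w_S$ corresponds to a coset $S$ of a subgroup of order $p$,
and
$$(\nu-\kappa)(w_S)=-(p-1)!\sum_{s\in S}s=\sum_{s\in S}s .$$
So we can put $h(w_S)=\sum_{s\in S}[o_S,s]$. This choice is
equivariant.

Now consider the $G$-map
$$\Psi=\nu-h\circ\Gamma^p(\partial):\ \Gamma^pC_1\to C_1(\cY,\FF).$$
By the naturality of $\nu$, we have
$\partial\Psi=\kappa\circ\Gamma^p(\partial)=0$. Thus $\Psi$ takes
values in $\cX$. Its restriction to $\Gamma^pX$ is $\nu$, and its
values involve no fixed edge.

The module $\Gamma^pC_1$ is a direct sum of free modules and of
modules $\FF[G/C]$ generated by singular basis elements $w$. For such
a $w$, Lemma \ref{lem:cyclic}(ii) gives $\Psi(w)=\tr_Cy$ with
$y\in\cX$. On the summand generated by $w$, the map $\Psi$ is
therefore the composite of the map $\FF[G/C]\to\FF G$,
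$w\mapsto\tr_C(1)$, with the map $\FF G\to\cX$, $1\mapsto y$. Hence
$\Psi$ factors through a free module.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:relation}]
Let
$$\Gamma^pX\xrightarrow{\ j\ }Q\xrightarrow{\ \rho\ }\cX$$
be the factorization of Lemma \ref{lem:factor}. Since $Q^*$ is free,
there is $\phi_0\in Q^*$ such that $g\phi_0-\phi_0=c_g\circ\rho$ for
all $g\in G$. The form $\phi=\phi_0\circ j\in S^p(X^*)$ then satisfies
$$g\phi-\phi=c_g\circ\nu=c_g^{\,p}.$$

Each $c_g$ vanishes on $B$, so the pullback $f\in S^p(P^*)$ of $\phi$
is $G$-invariant. To see that $f$ is a trace, it is enough to show
that it vanishes on the singular basis elements of $\Gamma^pP$.
Indeed, $f$ is then a linear combination of sums over free orbits of
monomials.

Let $w\in\Gamma^pX$ be the image of a singular basis element with
stabilizer $C$. Then $w$ is fixed by $C$ and $\nu(w)=0$. Since $Q$ is
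free, $j(w)=\tr_Cz$ for some $z\in Q$. The element $y=\rho(z)$
satisfies $\tr_Cy=\nu(w)=0$. With $\ell$ as in Lemma
\ref{lem:cyclic}(i), we obtain
\begin{align*}
\phi(w)&=\sum_{g\in C}(g\phi_0)(z)=\sum_{g\in C}(g\phi_0-\phi_0)(z)
=\sum_{g\in C}c_g(y)\\
&=\sum_{g\in C}(g\ell-\ell)(y)=\ell(\tr_Cy)-p\,\ell(y)=0 .\qedhere
\end{align*}
\end{proof}

\section{Descent to the homology of the surface}\label{sect:descent}

The form given by Proposition \ref{pro:relation} need not factor
through $W=X/B$. We now remove its dependence on $B$, one degree at a
time, by stabilizing.

\begin{pro}\label{pro:descent}
Suppose that $\alpha$ is unramified. After $p$ stabilizations, there
is a form $\phi\in S^p(W^*)$ satisfying
\textup{(\ref{eqn:coboundary})}.
\end{pro}

\begin{proof}
Filter $S^p(X^*)$ by the submodules
$$\Fil_i=S^{p-i}(W^*)\cdot S^i(X^*),\qquad 0\leq i\leq p .$$
Then $\Fil_0=S^p(W^*)$ and $\Fil_p=S^p(X^*)$, and for $i\geq1$,
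$$\Fil_i/\Fil_{i-1}=S^{p-i}(W^*)\otimes S^i(B^*)\ \subset\
S^{p-i}(W^*)\otimes S^i(P^*).$$
Start with the form $\phi\in\Fil_p$ of Proposition
\ref{pro:relation}. Suppose inductively that we have a solution
$\phi\in\Fil_i$ of (\ref{eqn:coboundary}), where $i\geq1$. We will
find a solution in $\Fil_{i-1}$ after one stabilization.

Since $c_g^{\,p}\in\Fil_0$, the image $\sigma$ of $\phi$ in
$\Fil_i/\Fil_{i-1}$ is $G$-invariant. Moreover,
$$\sigma=\tr_G\tau\qquad\text{for some }
\tau\in S^{p-i}(W^*)\otimes S^i(P^*).$$
For $i=p$, this is the last assertion of Proposition
\ref{pro:relation}. For $i<p$, the monomials of degree $i$ on $P$
have trivial stabilizers. So $S^i(P^*)$ is free, and the same is true
of its tensor product with $S^{p-i}(W^*)$.

Now stabilize. Using the map $B^+\to P$, pull back $\tau$ to an
element
$$\tau^+\in S^{p-i}((W^+)^*)\otimes S^i((B^+)^*)
=\Fil_i^+/\Fil_{i-1}^+ .$$
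The pullback $\phi^+$ of $\phi$ lies in $\Fil_i^+$, and its image in
this quotient is $\tr_G\tau^+$. The element $\tau^+$ is a sum of
products $f_1f_2\cdots f_p$, in which each factor is $E$-invariant
and is of the kind considered in Lemma \ref{lem:stab}(i). Write
$f_1=\tr_{E_1}\mu$ and $f_2=\tr_{E_2}\mu'$, where $\mu$ is fixed by
$E_2$ and $\mu'$ is fixed by $E_1$. Then
$$f_1f_2f_3\cdots f_p=\tr_E(\mu\mu' f_3\cdots f_p).$$
It follows that $\tr_G\tau^+$ lies in the image of
$\tr_{G^+}=\tr_G\tr_E$ on $\Fil_i^+/\Fil_{i-1}^+$. So there is
$\zeta\in\Fil_i^+$ such that
$$\phi^+-\tr_{G^+}\zeta\in\Fil_{i-1}^+ .$$
Since $\tr_{G^+}\zeta$ is invariant, this form is again a solution of
(\ref{eqn:coboundary}). After $p$ steps we arrive at a solution in
$\Fil_0$.
\end{proof}

\section{Proofs of the main theorems}\label{sect:proofs}

\begin{proof}[Proof of Theorem \ref{thm:steps}]
Part (i) was proved in Section \ref{sect:unramified}. Part (ii)
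follows from Propositions \ref{pro:descent} and \ref{pro:reduction},
since stabilization changes neither $\exp G$ nor the order of
$\alpha$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:schur} and \ref{thm:bog}]
Consider the following statement.
\begin{enumerate}
\item[$(*)_k$] There is a finite $p$-group $G$ of exponent dividing
$p^k$ and a class in $H^2(G,\TT)$ of order $p^{\lfloor 3k/2\rfloor}$,
which is unramified if $k$ is odd.
\end{enumerate}
If $k$ is even, then $\lfloor 3(k+1)/2\rfloor=\lfloor 3k/2\rfloor+1$,
and $(*)_k$ implies $(*)_{k+1}$ by Theorem \ref{thm:steps}(i). If $k$
is odd, then $\lfloor 3(k+1)/2\rfloor=\lfloor 3k/2\rfloor+2$, and
$(*)_k$ implies $(*)_{k+1}$ by Theorem \ref{thm:steps}(ii).

For $p$ odd, we start the induction with Saltman's example
\cite{Sal}. Let $U$ be the relatively free group of class two and
exponent $p$ on generators $a_1,b_1,a_2,b_2$, so that
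$[U,U]=\Lambda^2\FF^4$. Let $\omega=a_1\wedge b_1+a_2\wedge b_2$ and
$G=U/\langle\omega\rangle$. The central extension $U\to G$, with
$\langle\omega\rangle\cong\FF\subset\TT$, defines a class in
$H^2(G,\TT)$. It has order $p$, because $\omega\in[U,U]$. The
commutator of two elements of $U$ is a decomposable element of
$\Lambda^2\FF^4$, and no nonzero multiple of $\omega$ is
decomposable. So lifts of commuting elements of $G$ commute, and the
class is unramified. This proves $(*)_1$.

For $p=2$, the statement $(*)_2$ holds by \cite{BKW}, where a finite
group of exponent $4$ is shown to have a Schur multiplier of exponent
$8$. The case $p=2$, $k=1$ of Theorem \ref{thm:schur} is given by
$\ZZ/2\times\ZZ/2$.

Thus $(*)_k$ holds for all $k\geq1$ if $p$ is odd, and for all
$k\geq2$ if $p=2$. Replacing $G$ by $G\times\ZZ/p^k$ and inflating
the class, we can make the exponent exactly $p^k$. Since $H^2(G,\TT)$
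is dual to $M(G)$, both theorems follow.
\end{proof}

\end{document}
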